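\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\def\R{\mathbb{R}}
\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\bC{\mathbf{C}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Einstein Metrics on Open Manifolds]{On the Homotopy Type of the Constraint Equations and Einstein Metrics on Open Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every open manifold of dimension at least four carries, for each real number $\lambda$, both a Riemannian and a Lorentzian metric with $\Ric=\lambda g$. In particular, every such manifold is Ricci-flat for some metric, and underlies a vacuum spacetime. The metrics are in general incomplete. The proof studies the Haefliger classifying space of the sheaf of solutions of the constraint equations which have no infinitesimal symmetry. We show that the discrete category of such solutions on $\R^m$, with embeddings as arrows, which models this space by work of Segal and Carchedi, is $m$-connected over $B\GL_m$. We also obtain a Runge approximation theorem for Riemannian Einstein metrics.
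\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper we show that the Einstein equation places no restriction on the topology of an open manifold of dimension $n\ge 4$. We use the language of Carchedi \cite{Ca1}, who extends a theorem of Segal \cite{Se}. Any sheaf on $m$-manifolds and their local diffeomorphisms has a homotopy type. It is that of a Haefliger classifying space, and it is computed by the discrete category whose objects are the sections over $\R^m$ and whose arrows are embeddings. Carchedi's examples are the sheaves of symplectic forms and of Riemannian metrics. We take instead the Cauchy data of the Einstein equation, in dimension $m=n-1$, and turn zigzags of such data, which can be read as paths in categories of this kind, into Einstein metrics in dimension $n$.

\subsection{Einstein Metrics on Open Manifolds}
The basic existence question for Einstein metrics asks which manifolds carry one \cite{Be}. Its Lorentzian counterpart asks which manifolds underlie a vacuum spacetime. The obstructions of Hitchin--Thorpe, Myers and Cheeger--Gromoll all require compactness or completeness. One is led to the following problem.

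\begin{quote}
\emph{Does every open manifold of dimension at least four carry a Ricci-flat metric, or an Einstein metric with a prescribed constant?}
\end{quote}

For strict curvature inequalities, such as positive sectional curvature, the analogous problem is solved by Gromov's $h$-principle \cite{Gr}. That theorem does not apply to the Einstein equation. Indeed, Riemannian solutions are real analytic \cite{DK}, so they cannot be modified locally.

To our knowledge the problem has been open in both signatures, and two general constructions were available. First, a parallelizable open manifold immerses in any space form of the same dimension \cite{Ph}. Second, a solution of the constraint equations on a manifold $\Sigma$ gives an Einstein metric near $\Sigma\times 0$ in $\Sigma\times\R$. This is due to Choquet-Bruhat in the Lorentzian case \cite{CB}, and it holds for analytic data in the Riemannian case \cite{Ko,AMM}. Beyond these one has particular examples and the manifolds which immerse in them. The parallel problem for complex structures on open manifolds has recently been answered using holomorphic Haefliger structures \cite{GLA}; we do not use that work.

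\subsection{Cauchy Data and Zigzags}
An open $n$-manifold need not be a thickened hypersurface, but it is a thickened $m$-dimensional complex. It is therefore natural to look for Cauchy data on this complex, that is, for a map to the homotopy type of the sheaf of Cauchy data.

The gain is that restriction becomes invertible. To extend data over a cell in the usual sense, one has to fill in given boundary values. In the category of embeddings, one may instead extend the data a little, restrict to the new part, extend again in any direction, and so on. We prove that such zigzags connect any two data near a sphere, provided that the data have no infinitesimal symmetries. Both existence theorems follow from this statement.

\subsection{Organization and Main Results}
Section \ref{sec:review} collects the published results that we use. In Section \ref{sec:homotopy} we introduce the sheaf $\Phi_s$ of \emph{$s$-generic} solutions of the constraint equations on $m$-manifolds, together with its category $\bC(\Phi_s)$, and we prove:

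\begin{thm}\label{thm:conn}
For $m\ge 3$ and $s$ sufficiently large, the normal bundle map $B\bC(\Phi_s)\to B\GL_m$ is $m$-connected.
\end{thm}

In Section \ref{sec:lor} we deduce the Lorentzian existence theorem:

\begin{thm}\label{thm:lor}
Let $M$ be an open manifold of dimension $n\ge4$, and let $\lambda\in\R$. Then $M$ carries a Lorentzian metric with $\Ric=\lambda g$. There is one in every homotopy class of Lorentzian metrics.
\end{thm}

For example, $\mathbb{CP}^2$ minus a point underlies an oriented and time-oriented vacuum spacetime, although it has no spin structure (compare \cite{Ge}).

In Riemannian signature, smooth Cauchy data usually have no development. In Section \ref{sec:riem} we replace the development by an approximation theorem, proved in Appendix \ref{sec:app}, which we apply at each step of a zigzag. This gives our main result:

\begin{thm}\label{thm:riem}
Let $M$ be an open manifold of dimension $n\ge4$, and let $\lambda\in\R$. Then $M$ carries a Riemannian metric with $\Ric=\lambda g$.
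\end{thm}

Thus every closed connected manifold of dimension at least four becomes Ricci-flat after one point is removed. Call a metric \emph{generic} at a point if it has no non-zero formal Killing field there. Theorem \ref{thm:riem} is the case $W=\emptyset$ of the following nonlinear analogue of the Lax--Malgrange approximation theorem.

\begin{thm}\label{thm:runge}
Let $M$ be an open manifold of dimension $n\ge 4$. Let $W\subset M$ be a compact smooth domain such that no component of $M\setminus\inte W$ is compact. Then every generic Riemannian solution of $\Ric=\lambda g$ defined near $W$ is a limit in $C^\infty(W)$ of solutions defined on all of $M$.
\end{thm}

We claim nothing about completeness. For $\lambda\ge0$, Theorem \ref{thm:riem} is false for complete metrics, by the theorems of Myers and Cheeger--Gromoll.

\subsection{Background and Conventions}
Several of our arguments adapt known ideas. The passage from homotopies of solutions to concordances is Haefliger's \cite{Ha}; see \cite{Hu} for Riemannian foliations and \cite[\S2.2]{Gr} for general sheaves. That the constraint equations can be solved with control on supports in the absence of symmetries was discovered by Corvino, Corvino--Schoen and Chru\'sciel--Delay \cite{Co,CS,CD}. Beig, Chru\'sciel and Schoen showed that symmetries are non-generic \cite{BCS}. We need them to have infinite codimension, and prove this by an argument in the style of Tougeron \cite{To}. Alternating handle attachment with Mergelyan approximation is standard in Stein geometry \cite{Fo}, and the gauge term in the appendix is a form of DeTurck's trick.

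Manifolds are smooth, Hausdorff and second countable, except for spaces of germs. An \emph{open} manifold has no boundary and no compact component. Throughout, $n=m+1\ge 4$ and $\lambda\in\R$ are fixed, and \emph{Einstein} means $\Ric=\lambda g$. We put $\varepsilon=1$ in the Riemannian case and $\varepsilon=-1$ in the Lorentzian case.

\section{A Review of Classifying Spaces and Cauchy Data}\label{sec:review}

\subsection{The Homotopy Type of a Sheaf}
Let $\cF$ be a sheaf of sets on the category of $q$-manifolds and local diffeomorphisms.

\begin{dfn}
The category $\bC(\cF)$ has object set $\cF(\R^q)$. An arrow $u\to u'$ is an embedding $\varphi:\R^q\to\R^q$ with $\varphi^*u'=u$.

The \'etale groupoid $\Gamma(\cF)$ has as objects the germs of sections of $\cF$ at points of $\R^q$, with the sheaf topology. Its arrows are the germs of diffeomorphisms carrying one such germ to another.
\end{dfn}

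\begin{thm}[Carchedi \cite{Ca1,Ca2}]\label{thm:car}
There is a weak homotopy equivalence $B\bC(\cF)\to B\Gamma(\cF)$.
\end{thm}

The space $B\Gamma(\cF)$ classifies Haefliger $\Gamma(\cF)$-structures up to concordance. Taking derivatives gives the normal bundle map $B\Gamma(\cF)\to B\GL_q$. Its homotopy fiber $F\Gamma(\cF)$ classifies structures with trivialized normal bundle. A section $u\in\cF(V)$ defines a structure on $V$ with normal bundle $TV$. When $V$ is an open subset of $\R^q$, it thus defines a map $f_u:V\to F\Gamma(\cF)$. On open manifolds there is a converse, which rests on the transversality theorem of Gromov and Phillips.

\begin{thm}[Haefliger \cite{Ha}]\label{thm:hae}
Let $V$ be an open $q$-manifold. Every $\Gamma(\cF)$-structure on $V$, together with an isomorphism of its normal bundle with $TV$, is concordant to the pair defined by some $u\in\cF(V)$.
\end{thm}

\subsection{The Constraint Equations}

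\begin{dfn}
\textbf{Cauchy data} on an $m$-manifold are a pair $u=(\gamma,k)$, consisting of a Riemannian metric and a symmetric $2$-tensor. They are a \textbf{solution} if
\[
\cC(u):=\Big(\scal_\gamma-\varepsilon\big((\tr k)^2-|k|^2\big)-(n-2)\lambda,\ \ \dv k-d\tr k\Big)
\]
vanishes.
\end{dfn}

By the Gauss and Codazzi equations, an Einstein metric induces a solution on each cooriented hypersurface (spacelike if $\varepsilon=-1$). For $g=\varepsilon\,dt^2+\gamma_t$ and $k_t=\frac12\partial_t\gamma_t$, the tangential part of the Einstein equation is
\begin{equation}\label{eq:evol}
\partial_tk_t=\varepsilon\big(\Ric(\gamma_t)-\lambda\gamma_t\big)+2k_t^2-(\tr k_t)k_t .
\end{equation}
Given $u$, this determines $g$ as a formal series in $t$, called the \textbf{formal development} of $u$. We use the same term when $u$ is itself only a formal series at a point.

Let $P_u$ be the formal adjoint of the linearization $d\cC_u$. It acts on pairs consisting of a function $N$ and a $1$-form $Y$. Writing $DY$ for the symmetrized covariant derivative, it has the form
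\begin{equation}\label{eq:adj}
P_u(N,Y)=\big(\nabla^2N-(\Delta N)\gamma+O(N,Y,\nabla Y),\ \ -DY+(\dv Y)\gamma+O(N)\big).
\end{equation}
Here $O(\cdots)$ denotes terms linear in the listed arguments, with coefficients depending rationally on $j^2\gamma$ and $j^1k$.

\begin{thm}\label{thm:classical}
Let $u$ be a solution on $\Sigma$. In (a) and (b), $u$ may also be a formal solution at a point.
\begin{itemize}
\item[(a)] The formal development of $u$ is Einstein \cite{CB,Ko,AMM}.
\item[(b)] At each point, the formal solutions of $P_u(N,Y)=0$ correspond bijectively to the formal Killing fields of the formal development \cite{Mo,FM}.
\item[(c)] If $\varepsilon=-1$, there is an Einstein metric $-dt^2+\gamma_t$ near $\Sigma\times0$ inducing $u$. Its germ at $(x,0)$ is uniquely determined by the germ of $u$ at $x$ \cite{CB}.
\end{itemize}
\end{thm}

\begin{rmk}
Part (b) is usually stated for smooth Lorentzian metrics, but it comes from a local identity. A vector field along $\Sigma$ extends uniquely to a formal vector field $X$ such that $\mathcal L_Xg$ has no $dt$ components. This tensor solves the linearization of \eqref{eq:evol}, so it vanishes exactly when its Cauchy data do. By the Hamiltonian form of the Einstein equation \cite{FM}, these data are the image of $P_u(N,Y)$ under an invertible bundle map, where $N$ and $Y$ are constant multiples of the normal and tangential parts of $X|_\Sigma$. The identity is algebraic in the jets. It therefore holds for formal series, and the substitution $t\mapsto\sqrt{-1}\,t$ carries it from one signature to the other.
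\end{rmk}

\subsection{The Implicit Function Theorem of Nash and Gromov}

\begin{thm}[Gromov {\cite[\S\S2.3.2 and 2.2.2]{Gr}}]\label{thm:gromov}
Let $\mathcal D$ be a smooth differential operator of order $r$ on a manifold $V$, with values in a vector bundle. Let $\mathcal A$ be the set of smooth sections satisfying an open condition on jets of some finite order. Suppose that for $u\in\mathcal A$ the linearization $d\mathcal D_u$ has a right inverse which is a differential operator of fixed order, with coefficients depending smoothly on a finite jet of $u$.
\begin{itemize}
\item[(a)] Fix a Riemannian metric on $V$. There is a continuous map $(u,f)\mapsto I(u,f)\in\mathcal A$, defined on a fine $C^\infty$ neighborhood of $\mathcal A\times0$, such that
\[
I(u,0)=u,\qquad \mathcal D\big(I(u,f)\big)=\mathcal D(u)+f .
\]
The value of $I(u,f)$ at a point depends only on the restrictions of $u$ and $f$ to the unit ball about that point.
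\item[(b)] Suppose moreover that $\mathcal D$ and $\mathcal A$ are invariant under local diffeomorphisms, and that $V$ is open. Let $\mathcal R_\alpha$ be the bundle of $(r+\alpha)$-jets which satisfy the open condition and $j^\alpha\mathcal D(u)=0$. For large $\alpha$, the jet map from $\{u\in\mathcal A:\mathcal D(u)=0\}$ to the space of continuous sections of $\mathcal R_\alpha$ is a weak homotopy equivalence.
\end{itemize}
\end{thm}

In (b), and from now on, spaces of solutions carry the topology of smooth convergence on compact sets.

\section{The Homotopy Type of Generic Cauchy Data}\label{sec:homotopy}

\subsection{Generic Jets}

\begin{dfn}
Let $s\ge0$. Cauchy data $u$ are \textbf{$s$-generic} at $x$ if the linear map
\begin{equation}\label{eq:jetmap}
\big(j_x^{s+2}N,\ j_x^{s+1}Y\big)\longmapsto j_x^sP_u(N,Y)
\end{equation}
is injective. We write $\Phi_s$ for the sheaf of solutions which are $s$-generic at every point.
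\end{dfn}

This is an open condition on $(j^{s+2}_x\gamma,j^{s+1}_xk)$. It is invariant under diffeomorphisms and under $k\mapsto-k$.

\begin{lem}\label{lem:generic}
Data which are $s$-generic at $x$ are $(s+1)$-generic at $x$. A solution, or a formal solution, is $s$-generic at $x$ for some $s$ if and only if its formal development is generic at $(x,0)$.
\end{lem}

\begin{proof}
Let $\mathfrak n_s$ be the kernel of \eqref{eq:jetmap}. We claim that the truncation $\mathfrak n_{s+1}\to\mathfrak n_s$ is injective. An element of its kernel is a pair of homogeneous polynomials $N$ and $Y$, of degrees $s+3$ and $s+2$. The second component of \eqref{eq:adj} and its trace show that $Y$ is a Euclidean Killing field. Its degree is at least two, so $Y=0$. The first component and its trace then show that the Hessian of $N$ vanishes, so $N=0$.

This proves the first assertion. It also shows that the finite dimensional spaces $\mathfrak n_s$ stabilize to the space of formal solutions of $P_u(N,Y)=0$. Now apply Theorem \ref{thm:classical}(b).
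\end{proof}

\begin{rmk}\label{rmk:generic}
By the same argument, a metric is generic at $x$ if and only if the map $j_x^{r+1}\xi\mapsto j_x^rD\xi$, on $1$-forms $\xi$, is injective for some $r$, and hence for all larger $r$. So genericity is an open condition on the jet of the metric, and on a compact set a single $r$ suffices.
\end{rmk}

For $s\ge-1$, let $J_s$ be the set of jets $(j^{s+2}\gamma,j^{s+1}k)$ of Cauchy data at $0\in\R^m$ with $j^s\cC=0$; for $s=-1$ there is no equation. For $s\ge0$, let $Z_s\subset J_s$ consist of the jets which are not $s$-generic. Both sets are semialgebraic, and $Z_s$ is cut out of $J_s$ by the maximal minors of \eqref{eq:jetmap}.

\begin{lem}\label{lem:tower}
The projection $J_{s+1}\to J_s$ is a real analytic bundle of non-empty affine spaces. In particular, $J_s$ is a contractible manifold, and each of its points extends to a formal solution.
\end{lem}

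\begin{proof}
The new unknowns are the homogeneous terms $h$ of $\gamma$ and $\ell$ of $k$, of degrees $s+3$ and $s+2$. The new equations are affine in them, with linear part
\begin{equation}\label{eq:lin}
(h,\ell)\longmapsto(\dv\dv h-\Delta\tr h,\ \ \dv\ell-d\tr\ell),
\end{equation}
computed with the constant metric $\gamma(0)$. It suffices to show that \eqref{eq:lin} is onto. For the first component, $h=f\gamma(0)$ gives $(1-m)\Delta f$, and $\Delta$ is onto on polynomials. For the second, $\ell-(\tr\ell)\gamma(0)$ is an arbitrary symmetric tensor. In orthonormal coordinates, every polynomial $1$-form is the divergence of a diagonal one.
\end{proof}

\begin{lem}\label{lem:dense}
Every $z\in J_s$ extends to a formal solution whose development is generic.
\end{lem}

\begin{proof}
We may assume that $\gamma(0)$ is the standard metric. For a formal metric $g$, let $\mathfrak k(g)$ be the space of pairs $(X,A)$, consisting of a vector and a skew endomorphism at the origin, such that
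\begin{equation}\label{eq:kill}
\nabla_X\nabla^j\Rm+A\cdot\nabla^j\Rm=0\quad\text{at the origin, for all } j\ge0 .
\end{equation}
The $1$-jet of a formal Killing field determines that field and lies in $\mathfrak k(g)$. Among the formal solutions extending $z$, choose one whose development $g$ minimizes $\dim\mathfrak k(g)$. We show that $\mathfrak k(g)=0$.

The space $\mathfrak k(g)$ is already cut out by the equations \eqref{eq:kill} with $j\le j_0$, for some $j_0$. Fix $d>\max(j_0+3,s+2)$ and $\tau\in\mathbb C$ with $\tau^2=-\varepsilon$. Let $\theta$ be any unit covector on $\R^m$. Since $m\ge3$, we can choose $e_1,e_2$ so that $\theta,e_1,e_2$ are orthonormal. For $c\in\mathbb C$, put
\[
\omega=\theta+\tau\,dt,\qquad b=e_1\otimes e_1-e_2\otimes e_2,\qquad h=\operatorname{Re}\big(c\,(\theta(x)+\tau t)^d\big)\,b .
\]
On each slice $t=\mathrm{const}$, the tensor $h$ is trace-free and divergence-free, and $\partial_t^2h=-\varepsilon\Delta h$. So $h$ solves the flat linearization of \eqref{eq:evol}, and its Cauchy data lie in the kernel of \eqref{eq:lin}.

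Add these data to the jet in $J_{d-2}$ of the chosen solution, and extend the result to a formal solution by Lemma \ref{lem:tower}. This solution still extends $z$. By \eqref{eq:evol}, its development is $g'=g+h$ modulo terms of degree greater than $d$. At the origin, the tensors $\nabla^j\Rm$ with $j<d-2$ are therefore unchanged, and $\nabla^{d-2}\Rm$ changes by a non-zero real multiple of
\[
\operatorname{Re}\big(c\,\omega^{\otimes(d-2)}\otimes\rho\big).
\]
Here $\rho\neq0$ is the Kulkarni--Nomizu product of $\omega\otimes\omega$ and $b$. It follows that $\mathfrak k(g')\subset\mathfrak k(g)$, and the two are equal by minimality.

Let $(X,A)\in\mathfrak k(g)$. Subtract the equations \eqref{eq:kill} with $j=d-3$ for $g$ and $g'$. Since $c$ is arbitrary, we find $\omega(X)=0$. As $\theta$ varies, the covectors $\omega$ span $\mathbb C^n$, so $X=0$. The equations with $j=d-2$ now give $A\cdot(\omega^{\otimes(d-2)}\otimes\rho)=0$. Hence every $\omega$ is an eigenvector of $A$. The eigenvalue depends continuously on $\theta\in S^{m-1}$ and takes finitely many values, so it is constant. Thus $A$ is both scalar and skew, and $A=0$.
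\end{proof}

\begin{prop}\label{prop:codim}
The codimension of $Z_s$ in $J_s$ tends to infinity with $s$.
\end{prop}

\begin{proof}
For $s'>s$, the set $Z_{s'}$ lies over $Z_s$ by Lemma \ref{lem:generic}. So the codimension is non-decreasing, and it is enough to show that it eventually increases by one.

Decompose $Z_s$ into finitely many connected semialgebraic analytic manifolds, and choose a point in each. By Lemmas \ref{lem:dense} and \ref{lem:generic}, for large $s'$ each chosen point has an $s'$-generic extension. The preimage of a stratum in $J_{s'}$ is a connected analytic manifold, and the equations of $Z_{s'}$ do not vanish identically on it. So $Z_{s'}$ has positive codimension in each of these preimages.
\end{proof}

From now on, $s$ is so large that $Z_s$ has codimension at least $m+2$. By general position, $J_s\setminus Z_s$ is then $m$-connected.

\subsection{Zigzags of Solutions}
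Theorem \ref{thm:gromov} applies to $\cC$ on the set of $s$-generic data. Indeed, an injective bundle map $p$ has the left inverse $(p^*p)^{-1}p^*$. Applied to \eqref{eq:jetmap}, this gives a differential operator of order $s$ which is a left inverse of $P_u$, and whose coefficients depend smoothly on a finite jet of $u$. Its formal adjoint is a right inverse of $d\cC_u$.

\begin{lem}\label{lem:glue}
Let $v\in\Phi_s(\Sigma)$, let $U\subset\Sigma$ be open, and let $C\subset U$ be compact. Suppose that $v_j$ are solutions on $U$ converging to $v|_U$. Then for large $j$ there are $w_j\in\Phi_s(\Sigma)$, converging to $v$, with $w_j=v_j$ near $C$ and $w_j=v$ outside a compact subset of $U$.
\end{lem}

\begin{proof}
Choose a cutoff function $\chi\in C_c^\infty(U)$ equal to $1$ near $C$, and put $u_j=v+\chi(v_j-v)$. The error $\cC(u_j)$ tends to zero and is supported in the compact set $\supp\chi\cap\supp(1-\chi)$. Choose the metric in Theorem \ref{thm:gromov}(a) so that the closed unit neighborhood of this set is a compact subset of $U\setminus C$. Then $w_j=I(u_j,-\cC(u_j))$ is an $s$-generic solution. It converges to $v$, and it equals $u_j$ outside that neighborhood.
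\end{proof}

For $0\le i<m$, put $S=S^i$ and $V=S\times\R^{m-i}$. We regard $V$ as an open subset of $\R^m$ by means of
\begin{equation}\label{eq:polar}
S^i\times\R\times\R^{m-i-1}\longrightarrow\R^{i+1}\times\R^{m-i-1},\qquad (y,r,z)\longmapsto(e^ry,z).
\end{equation}

\begin{prop}\label{prop:zigzag}
The set $\Phi_s(\R^m)$ is non-empty. Any two elements $u,u'\in\Phi_s(V)$ are joined by a sequence
\[
u=v_0,\ v_1,\ \dots,\ v_l=u'
\]
in $\Phi_s(V)$ such that, for each $a$, we have $v_{a-1}=v_a$ near $S\times c_a$ for some $c_a\in\R^{m-i}$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:tower}, the fiber of the bundle $\mathcal R_\alpha$ is an iterated affine bundle over $J_s\setminus Z_s$, so it is $m$-connected. By Theorem \ref{thm:gromov}(b), the spaces $\Phi_s(\R^m)$ and $\Phi_s(V)$ are non-empty and path connected.

The existence of a sequence as in the statement is an equivalence relation on $\Phi_s(V)$. Suppose that $v_j\to v$. For large $j$, Lemma \ref{lem:glue} gives an element which equals $v_j$ near $S\times0$, and equals $v$ near $S\times c$ when $|c|$ is large. So $v_j$ is equivalent to $v$. As the topology is metrizable, every equivalence class is open. By connectedness there is only one class.
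\end{proof}

\begin{rmk}
Consider the sheaf $\Phi_s^S:U\mapsto\Phi_s(S\times U)$ on $(m-i)$-manifolds. Restricting to small balls about the points $c_a$ turns the sequence above into a zigzag
\[
v_0\longleftarrow\cdot\longrightarrow v_1\longleftarrow\cdots\longrightarrow v_l
\]
in the category $\bC(\Phi_s^S)$. So the homotopy type of this sheaf is connected. We do not assert that $u$ and $u'$ are the two ends of a single solution on a cylinder.
\end{rmk}

\subsection{The Connectivity of the Classifying Space}

\begin{proof}[Proof of Theorem \ref{thm:conn}]
By Theorem \ref{thm:car}, we have to show that the non-empty space $F\Gamma(\Phi_s)$ is $(m-1)$-connected. Let $i<m$. A map $S^i\to F\Gamma(\Phi_s)$ extends to $V$ by projection. By Theorem \ref{thm:hae}, the extension is homotopic to $f_u$ for some $u\in\Phi_s(V)$.

Let $u'$ be the restriction to $V$ of an element of $\Phi_s(\R^m)$, and join $u$ to $u'$ as in Proposition \ref{prop:zigzag}. The framed structures defined by $v_{a-1}$ and $v_a$ agree on $S\times c_a$, which is a deformation retract of $V$. Hence all the maps $f_{v_a}$ are homotopic. The last one extends over $\R^m$, so it is null-homotopic.
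\end{proof}

\section{Einstein Metrics on Open Manifolds}

\subsection{Lorentzian Metrics}\label{sec:lor}
In this subsection $\varepsilon=-1$.

\begin{proof}[Proof of Theorem \ref{thm:lor}]
Homotopy classes of Lorentzian metrics on $M$ correspond to homotopy classes of splittings $TM=E\oplus L$, with $L$ a timelike line bundle. Such splittings exist because $M$ is open. Fix one.

The group $\{\pm1\}$ acts on $\Gamma(\Phi_s)$ by $(\gamma,k)\mapsto(\gamma,\pm k)$. Let $\Gamma$ be the semidirect product. Its arrows are the pairs $(\varphi,\sigma)$, where $\sigma=\pm1$ and $\varphi$ is a germ with $\varphi^*(\gamma',k')=(\gamma,\sigma k)$. The map
\[
B\Gamma\longrightarrow B\GL_m\times B\{\pm1\}
\]
has homotopy fiber $F\Gamma(\Phi_s)$, which is $(m-1)$-connected by Theorem \ref{thm:conn}. The open manifold $M$ has the homotopy type of a complex of dimension at most $m$. So the map classifying $(E,L)$ lifts to $B\Gamma$.

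Let $\cF$ be the sheaf of Lorentzian Einstein metrics on $n$-manifolds. Send a germ of data at $x$ to the germ at $(x,0)$ of the metric in Theorem \ref{thm:classical}(c), and send $(\varphi,\sigma)$ to the germ of $(x,t)\mapsto(\varphi(x),\sigma t)$. By the existence and uniqueness in that theorem, this is a continuous functor $\Gamma\to\Gamma(\cF)$.

We obtain a $\Gamma(\cF)$-structure on $M$ whose normal bundle is $E\oplus L=TM$, with $L$ timelike. By Theorem \ref{thm:hae}, it is concordant to the structure of an Einstein metric on $M$. The Lorentzian inner product on the normal bundle of the concordance shows that this metric lies in the given homotopy class.
\end{proof}

\subsection{Riemannian Metrics}\label{sec:riem}
From now on $\varepsilon=1$.

\begin{dfn}
A compact subset $K$ of a manifold is \textbf{tame} if each of its points is the origin of a chart in which $K$ is a finite union of sets, each defined by some of the conditions $x_a\le0$ and $x_a=0$.
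\end{dfn}

The next theorem takes the place of Theorem \ref{thm:classical}(c). Its proof is in Appendix \ref{sec:app}.

\begin{thm}\label{thm:approx}
Let $K$ be a tame compact subset of an open $n$-manifold, and let $g$ be a Riemannian metric defined near $K$ and generic at every point of $K$. Suppose that $\Ric(g)-\lambda g$ vanishes to infinite order on $K$, and vanishes identically near the closure of $\inte K$. Then there are generic Einstein metrics $g_j$, defined on neighborhoods of $K$, such that every derivative of $g_j-g$ tends to zero uniformly on $K$.
\end{thm}

\begin{prop}\label{prop:handle}
Let $W$ be a compact $n$-manifold without closed components, and let $W_1$ be obtained from $W$ by attaching a collar and a handle of index at most $n-1$. Every generic Einstein metric $g$ defined near $W$ is a limit in $C^\infty(W)$ of generic Einstein metrics defined near $W_1$.
\end{prop}

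\begin{proof}
For a handle of index zero, we only need a generic Einstein metric on some ball. Realize a formal development from Lemma \ref{lem:dense} by a smooth metric, using Borel's lemma, and apply Theorem \ref{thm:approx} with $K$ a point.

Now let the index be $i+1$, where $0\le i<m$.

\emph{Step 1: The ambient manifold.} The attaching region is a copy of $V=S\times\R^{m-i}$ in $\partial W$. Choose an outer collar $\partial W\times[-1,1)$, with coordinate $t$ and with $\partial W=\{t=-1\}$, on which $g$ is defined, Einstein and generic. By Lemma \ref{lem:generic} and compactness, the data induced on $\partial W\times0$ are $s$-generic for some $s$, which we take large. Let $u\in\Phi_s(V)$ be their restriction to $V\times0$. Using \eqref{eq:polar}, form the open manifold
\[
\mathcal Y=\Big(W\cup\big(\partial W\times[-1,-\tfrac12)\big)\Big)\ \cup\ \big(V\times(-1,1)\big)\ \cup\ \big(\R^m\times(-\tfrac14,\tfrac14)\big).
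\]
It is Hausdorff, since $t$ separates the first piece from the third. The hypersurface $t=0$ is cooriented by $dt$.

A \emph{stem ending at} $c\in\R^{m-i}$ is a subset of $V\times[-1,0]$ of the form
\[
\alpha=\{(y,\phi(t),t):y\in S,\ -1\le t\le0\},
\]
where $\phi$ is smooth, equals $0$ near $t=-1$, and equals $c$ near $t=0$. We say that $v\in\Phi_s(V)$ is \emph{reached at} $c$ if there are a closed ball $B$ centered at $c$, stems $\alpha_j$ ending at $c$, and generic Einstein metrics $g_j$ on neighborhoods of $W\cup\alpha_j\cup(S\times B\times0)$, such that:
\begin{itemize}
\item $g_j\to g$ in $C^\infty(W)$;
\item the data induced by $g_j$ on $S\times B\times0$ converge smoothly to $v$.
\end{itemize}
This property depends only on the germ of $v$ along $S\times c$. The constant sequence $g$ shows that $u$ is reached at $0$.

\emph{Step 2: Extension along the hypersurface.} Let $\Sigma$ be $V$ or $\R^m$. Let $v\in\Phi_s(\Sigma)$, and suppose that $v|_V$ is reached at $c$, by metrics $g_j$ and stems $\alpha_j$. Let $Q\subset\Sigma$ be a compact smooth domain containing $S\times c$ in its interior. We claim that there are generic Einstein metrics $g_j'$ near $W\cup\alpha_j\cup(Q\times0)$ which converge to $g$ in $C^\infty(W)$, and whose data on $Q$ converge to $v$.

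By Lemma \ref{lem:glue}, there are $w_j\in\Phi_s(\Sigma)$ which converge to $v$ and agree with the data of $g_j$ near $S\times c$. Fix $j$, and let $\nu$ be the unit normal of $\Sigma\times0$ for $g_j$. Let $\psi$ be a cutoff function on $\Sigma$, equal to $1$ near $S\times c$ and with small support. In the coordinates of $\R^m\times\R$, put
\[
\Theta(x,t)=\psi(x)\exp_{(x,0)}(t\nu)+(1-\psi(x))\,(x,t).
\]
This is the identity on $t=0$, and $\partial_t\Theta$ has positive $t$-component there. So $\Theta$ is a diffeomorphism near $Q\times0$.

Near $S\times c\times0$, the metric $\Theta^*g_j$ has the form $dt^2+\gamma_t$, and its Taylor series in $t$ is the formal development of $w_j$. By Borel's lemma, realize this formal development by a smooth metric near $Q\times0$. Patch it to $\Theta^*g_j$ with a second cutoff function, which does not change the Taylor series, and push the result forward by $\Theta$. The resulting metric equals $g_j$ near $S\times c\times0$, which is the intersection of the compact sets $W\cup\alpha_j$ and $Q\times0$.

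We thus obtain a metric $\hat g$ near the union of these two sets. It equals $g_j$ near $W\cup\alpha_j$, and induces $w_j$ on $Q$. Along $Q\times0$ it is Einstein to infinite order by Theorem \ref{thm:classical}(a), and generic by Lemma \ref{lem:generic}.

Choose a compact smooth neighborhood $W'$ of $W\cup\alpha_j$, so small that $\hat g=g_j$ near $W'$ and that $W'$ misses $\partial Q\times0$. Take its boundary transverse to $\Sigma\times0$. Then $K=W'\cup(Q\times0)$ is tame, and the closure of its interior is $W'$. Theorem \ref{thm:approx} gives a generic Einstein metric $g_j'$ near $K$ which is as close to $\hat g$ on $K$ as we wish. Letting the accuracy increase with $j$ proves the claim.

\emph{Step 3: Following the zigzag.} If $v\in\Phi_s(V)$ is reached at $c$, then it is reached at every $c'$. To see this, apply Step 2 with $\Sigma=V$ and $Q=S\times B'$, where $B'$ is a closed ball with $c$ and $c'$ in its interior. The domain of $g_j'$ contains $Q\times[-\eta,0]$ for some $\eta>0$, which we take so small that $\alpha_j$ is vertical for $t\ge-\eta$. So this domain contains a stem ending at $c'$: follow $\alpha_j$ up to $t=-\eta$, and then move from $c$ to $c'$ along a segment.

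Let $u'$ be the restriction of some $\tilde u\in\Phi_s(\R^m)$, and join $u$ to $u'$ as in Proposition \ref{prop:zigzag}. If $v_{a-1}$ is reached at some point, then it is reached at $c_a$, and hence so is $v_a$. By induction, $u'$ is reached at $0$.

\emph{Step 4: The handle.} Apply Step 2 with $\Sigma=\R^m$, with $v=\tilde u$ and $c=0$, and with $Q$ a large ball. The domain of $g_j'$ contains $\alpha_j$ and the unit disc of $\R^{i+1}\times0\subset Q\times0$. After the corner is rounded, their union is an $(i+1)$-disc attached to $W$ along $S\times0$. It consists of a flat disc together with the product of $S$ and a curve in $\R^{m-i}\times\R$.

Transport the coordinate frame of $\R^{m-i}$ along this curve as a normal frame. We can arrange that it ends as $(\pm\partial_t,\partial_z)$, in the notation of \eqref{eq:polar}, and this frame extends over the flat disc. So the disc has the attaching map and the framing of the given handle. Therefore a neighborhood of $W_1$ embeds in the domain of $g_j'$ by a map which is the identity on $W$. The pullbacks of the metrics $g_j'$ have the required properties.
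\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:runge} and \ref{thm:riem}]
No component of $M\setminus\inte W$ is compact. So there is an exhaustion $W=W_0\subset W_1\subset\cdots$ of $M$ in which each step attaches a collar and at most one handle, of index at most $n-1$; see \cite{Ph}.

Let $g_0$ be the given metric. Fix $\eta>0$, an integer $r$, and a background metric with which to measure norms. Proposition \ref{prop:handle} gives successively generic Einstein metrics $g_l$ near $W_l$ such that
\[
\|g_{l+1}-g_l\|_{C^{r+l}(W_l)}<2^{-l-1}\eta,\qquad g_{l+1}\ge(1-2^{-l-1})\,g_l\ \text{ on }W_l .
\]
A step without a handle only requires stretching a collar. The sequence converges smoothly on compact sets. Its limit is positive definite, is Einstein, and lies within $\eta$ of $g_0$ in $C^r(W)$. Taking $W=\emptyset$ gives Theorem \ref{thm:riem}.
\end{proof}

\appendix

\section{Proof of Theorem \ref{thm:approx}}\label{sec:app}

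We solve the Einstein equation on a fixed closed manifold, with an unknown source which vanishes near $K$. The main point is an estimate which stays uniform as the support of the source approaches $K$.

\subsection{The Operators}
Choose a compact smooth neighborhood of $K$, each of whose components meets $K$. Let $X$ be its double, and extend $g$ from a neighborhood of $K$ to $X$. No component of $X$ lies in $K$. Since $g$ is generic on $K$, it has no non-zero Killing field on $X$. We use $g$ to integrate, to form adjoints, and to identify covariant with contravariant tensors.

For a metric $g'=g+h$, put
\[
\cE(h)=\Big(\Ric(g')-\tfrac12\scal_{g'}g'+\tfrac{n-2}{2}\lambda g'\Big)^{\sharp}\,\frac{dv_{g'}}{dv_g},
\]
where $\sharp$ raises both indices with $g'$. This vanishes exactly where $g'$ is Einstein. The tensor $T=\cE(0)$ vanishes to infinite order on $K$. Up to sign, $\cE$ is the gradient of the Einstein--Hilbert functional with cosmological term. So its linearization $L$ at $0$ is formally self-adjoint.

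Write the connection of $g'$ as $\nabla'_a\xi_b=\nabla_a\xi_b-C(h)^c_{ab}\xi_c$. The contracted Bianchi identity says that
\begin{equation}\label{eq:bianchi}
\int_X\cE(h)^{ab}\,\nabla'_a\xi_b=0\qquad\text{for all $1$-forms }\xi .
\end{equation}
In particular $D^*T=0$. Let $H$ be the formal adjoint of the linearization of $C$ at $0$; it has order one. Differentiating \eqref{eq:bianchi} at $h=0$ gives
\begin{equation}\label{eq:LD}
LD\xi=H(T\otimes\xi).
\end{equation}

The formally self-adjoint operator $A=L+DD^*$ is elliptic. To see this, fix a unit covector $\omega$, and split the symmetric tensors into the products $\omega\odot\beta$ and the tensors $b$ on $\omega^\perp$. The symbol of $DD^*$ is invertible on the first summand and zero on the second. The symbol of $L$ is zero on the first. On the second it is $b\mapsto\frac12\big(b-(\tr b)\,g|_{\omega^\perp}\big)$, which is invertible as $n>2$.

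Fix $p>n$, and let $q$ be the conjugate exponent.

\subsection{The Domains}
Put $\Omega=X\setminus K$, and let $\varrho$ be the distance to $K$. Cover $X$ by finitely many charts $(-3,3)^n$, in each of which $K$ is empty or has the form in the definition of tameness, and such that the cubes $(-1,1)^n$ still cover. In each chart, take all boxes which miss $K$ and whose factors are among $(-2,2)$, $(-2,0)$ and $(0,2)$. For $j\ge2$, move every face of every such box inward by $1/j$, and let $\Omega_j$ be the union of the resulting boxes. There are constants $0<c_1<c_2$ with
\[
\{\varrho\ge c_2/j\}\subset\Omega_j\subset\{\varrho\ge c_1/j\}.
\]
The second inclusion is clear. For the first, take a point of $(-1,1)^n$ with $\varrho\ge c_2/j$. For each of the sets making up $K$, it violates one defining condition by more than $1/j$. The reversed conditions define a box which still contains the point after shrinking.

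The number of boxes is fixed, and their sides have lengths between $1$ and $4$. Summing the Korn and Sobolev inequalities for boxes (see \cite{AD}), we get
\begin{equation}\label{eq:korn}
\|\xi\|_{L^{q_1}(\Omega_j)}+\|\xi\|_{W^{1,q}(\Omega_j)}\le c\,\big(\|D\xi\|_{L^q(\Omega_j)}+\|\xi\|_{L^q(\Omega_j)}\big)
\end{equation}
for some $q_1>q$. Here and below, $c$ denotes a constant independent of $j$.

Choose cutoff functions $\chi_j$ which vanish where $\varrho\le2c_2/j$, equal $1$ where $\varrho\ge4c_2/j$, and satisfy $\nabla^l\chi_j=O(j^l)$ for each $l$. Then $T_j=\chi_jT$ has compact support in $\Omega_j$. In every $C^l$ norm, $T_j-T=O(j^{-\infty})$, meaning that it decays faster than every power of $j$.

\subsection{The Uniform Estimate}
The unknowns are symmetric tensors $h\in W^{2,p}(X)$ and $\sigma\in L^p(\Omega_j)$. We extend $\sigma$ by zero. Define
\[
F_j(h,\sigma)=\Big(\cE(h)+DD^*h-T_j-\sigma,\quad \xi\mapsto\int_{\Omega_j}(T_j+\sigma)^{ab}\,\nabla'_a\xi_b\Big),
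\]
with values in $L^p(X)\times W^{1,q}(\Omega_j)^*$. Since $W^{2,p}\subset C^1$, the maps $F_j$ are differentiable on a ball of fixed radius, with uniformly Lipschitz derivatives. Since $D^*T_j=D^*(T_j-T)$, integration by parts gives
\begin{equation}\label{eq:error}
\|F_j(0,0)\|=O(j^{-\infty}).
\end{equation}
The adjoint of $dF_j(0,0)$ is defined on $L^q(X)\times W^{1,q}(\Omega_j)$. It sends $(\kappa,\xi)$ to
\begin{equation}\label{eq:dual}
\big(A\kappa-H(T_j\otimes\xi),\ \ D\xi-\kappa|_{\Omega_j}\big)\ \in\ W^{-2,q}(X)\times L^q(\Omega_j).
\end{equation}
We first show that the limiting operator has no kernel. Forms on $\Omega_j$ or $\Omega$ are extended by zero when regarded as elements of $L^q(X)$.

\begin{lem}\label{lem:kernel}
Let $\kappa\in L^q(X)$ and $\xi\in W^{1,q}(\Omega)$. If $A\kappa=H(T\otimes\xi)$ on $X$ and $\kappa=D\xi$ on $\Omega$, then $\kappa=0$ and $\xi=0$.
\end{lem}

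\begin{proof}
Suppose that $\xi\in W^{l,q}(\Omega)$, with $l\ge1$. The tensors $T_j\otimes\xi$ form a Cauchy sequence in $W^{l,q}(X)$, so $T\otimes\xi\in W^{l,q}(X)$. By ellipticity, $\kappa\in W^{l+1,q}(X)$. On $\Omega$, the second derivatives of $\xi$ are linear combinations of the first derivatives of $D\xi=\kappa$ and of curvature terms in $\xi$. So $\xi\in W^{l+1,q}(\Omega)$. By induction, $\kappa$ is smooth on $X$ and $\xi$ is smooth on $\Omega$.

By Remark \ref{rmk:generic}, for some $r$ the bundle map $j^{r+1}\xi\mapsto j^rD\xi$ is injective on a neighborhood $U$ of $K$. Take its left inverse with respect to the fiber metrics induced by $g$ and its connection. This gives a differential operator $R$ on $U$ with $RD=\mathrm{id}$, whose coefficients are analytic in any chart in which $g$ is analytic.

The smooth tensor $\kappa-DR\kappa$ vanishes on $U\cap\Omega$. Its support is therefore a compact subset of the closure of $\inte K$. Near that set $T=0$, so $g$ is analytic in harmonic coordinates \cite{DK}, and $A\kappa=0$. By analytic elliptic regularity \cite{Mor}, $\kappa$ is analytic there, and hence so is $\kappa-DR\kappa$. The support of this tensor is consequently open as well as closed in $X$. Since $K$ contains no component of $X$, the support is empty.

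The forms $\xi$ on $\Omega$ and $R\kappa$ on $U$ agree on the overlap. They define a smooth form $\zeta$ on $X$ with $D\zeta=\kappa$. As $T$ vanishes on $K$, we have $T\otimes\zeta=T\otimes\xi$. So \eqref{eq:LD} gives $L\kappa=A\kappa$, that is, $DD^*\kappa=0$. Integrating by parts, we find $D^*\kappa=0$, and then
\[
\|\kappa\|_{L^2}^2=\langle\zeta,D^*\kappa\rangle=0 .
\]
Thus $\zeta$ is a Killing form on $X$, and so $\zeta=0$.
\end{proof}

\begin{lem}\label{lem:uniform}
For large $j$, every $f$ in the target of $F_j$ equals $dF_j(0,0)y$ for some $y$ with $\|y\|\le c\|f\|$.
\end{lem}

\begin{proof}
By duality, it suffices to bound the operators \eqref{eq:dual} below uniformly. If this is impossible, there are pairs $(\kappa_j,\xi_j)$ of norm one, along a sequence $j\to\infty$, whose images tend to zero.

By Rellich's theorem on compact subsets of $\Omega$, and the $L^{q_1}$ bound in \eqref{eq:korn}, a subsequence of the $\xi_j$ converges in $L^q(X)$. The limit $\xi$ lies in $W^{1,q}(\Omega)$. Hence $A\kappa_j\to H(T\otimes\xi)$ in $W^{-2,q}$. Consider the elliptic estimate
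\[
\|\kappa\|_{L^q}\le c\,\big(\|A\kappa\|_{W^{-2,q}}+\|\kappa\|_{W^{-1,q}}\big).
\]
Together with the compactness of $L^q\subset W^{-1,q}$, it shows that a further subsequence of the $\kappa_j$ converges in $L^q$, say to $\kappa$.

The pair $(\kappa,\xi)$ satisfies the hypotheses of Lemma \ref{lem:kernel}, so it is zero. It follows that $\|D\xi_j\|_{L^q(\Omega_j)}\to0$, and then \eqref{eq:korn} gives $\|\xi_j\|_{W^{1,q}(\Omega_j)}\to0$. This contradicts the normalization.
\end{proof}

\subsection{The Nonlinear Problem}

\begin{proof}[Proof of Theorem \ref{thm:approx}]
Let $j$ be large. Starting from $x_0=0$, put $x_{l+1}=x_l-y_l$, where $dF_j(0,0)y_l=F_j(x_l)$ as in Lemma \ref{lem:uniform}. By \eqref{eq:error} and the uniform Lipschitz bound on $dF_j$, each step at least halves $\|F_j(x_l)\|$. The iteration converges to a zero $(h_j,\sigma_j)$ of $F_j$ of norm $O(j^{-\infty})$. Put $g_j=g+h_j$.

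We check that the gauge term vanishes. Let $\beta=D^*h_j\in W^{1,p}$. By continuity, \eqref{eq:bianchi} holds with $h=h_j$ and $\xi=\beta$. Pair the first component of the equation $F_j=0$ with $\nabla'\beta$, and use the second component with $\xi=\beta|_{\Omega_j}$. We obtain $\int_X\langle D\beta,\nabla'\beta\rangle=0$, and therefore
\[
\|D\beta\|_{L^2}\le c\,\|h_j\|_{C^1}\|\beta\|_{L^2}.
\]
Since there are no Killing fields on $X$, Korn's inequality gives $\|\beta\|_{L^2}\le c\|D\beta\|_{L^2}$. So $\beta=0$ for large $j$. Hence $\cE(h_j)=T_j+\sigma_j$, and this vanishes on the neighborhood $\{\varrho<c_1/j\}$ of $K$.

On that neighborhood, $h_j$ solves the quasilinear system $\cE(h)+DD^*h=0$. The system is uniformly elliptic, because $A$ is elliptic and $h_j$ is small. Moreover, $h_j$ is bounded in $C^{1,\delta}$, with $\delta=1-n/p$. Interior Schauder estimates \cite{Mor}, on balls of radius comparable to $1/j$, show that $h_j$ is smooth there. They also bound each $C^l$ norm of $h_j$ on $\{\varrho<c_1/2j\}$ by a power of $j$. Interpolating with $\|h_j\|_{C^0}=O(j^{-\infty})$, we find that every derivative of $h_j$ tends to zero uniformly on $K$. By Remark \ref{rmk:generic}, the metric $g_j$ is generic near $K$ for large $j$.
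\end{proof}

\begin{thebibliography}{99}

\bibitem{AD} G.~Acosta and R.~G.~Dur\'an, \emph{Divergence Operator and Related Inequalities}, Springer, 2017.

\bibitem{AMM} B.~Ammann, A.~Moroianu and S.~Moroianu, The Cauchy problems for Einstein metrics and parallel spinors, \emph{Comm. Math. Phys.} 320 (2013).

\bibitem{BCS} R.~Beig, P.~T.~Chru\'sciel and R.~Schoen, KIDs are non-generic, \emph{Ann. Henri Poincar\'e} 6 (2005).

\bibitem{Be} A.~L.~Besse, \emph{Einstein Manifolds}, Springer, 1987.

\bibitem{Ca1} D.~Carchedi, On the homotopy type of higher orbifolds and Haefliger classifying spaces, \emph{Adv. Math.} 294 (2016).

\bibitem{Ca2} D.~Carchedi, \'Etale stacks as prolongations, \emph{Adv. Math.} 352 (2019).

\bibitem{CB} Y.~Choquet-Bruhat, \emph{General Relativity and the Einstein Equations}, Oxford University Press, 2009.

\bibitem{CD} P.~T.~Chru\'sciel and E.~Delay, On mapping properties of the general relativistic constraints operator in weighted function spaces, with applications, \emph{M\'em. Soc. Math. Fr.} 94 (2003).

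\bibitem{Co} J.~Corvino, Scalar curvature deformation and a gluing construction for the Einstein constraint equations, \emph{Comm. Math. Phys.} 214 (2000).

\bibitem{CS} J.~Corvino and R.~Schoen, On the asymptotics for the vacuum Einstein constraint equations, \emph{J. Differential Geom.} 73 (2006).

\bibitem{DK} D.~DeTurck and J.~Kazdan, Some regularity theorems in Riemannian geometry, \emph{Ann. Sci. \'Ecole Norm. Sup.} 14 (1981).

\bibitem{FM} A.~Fischer and J.~Marsden, The initial value problem and the dynamical formulation of general relativity, in \emph{General Relativity: An Einstein Centenary Survey}, Cambridge University Press, 1979.

\bibitem{Fo} F.~Forstneri\v{c}, \emph{Stein Manifolds and Holomorphic Mappings}, 2nd ed., Springer, 2017.

\bibitem{Ge} R.~Geroch, Spinor structure of space-times in general relativity I, II, \emph{J. Math. Phys.} 9 (1968) and 11 (1970).

\bibitem{Gr} M.~Gromov, \emph{Partial Differential Relations}, Springer, 1986.

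\bibitem{GLA} \emph{The Gromov--Landweber--Adachi problem concerning complex structures on open manifolds}, preprint, arXiv:2612.37064 (2026).

\bibitem{Ha} A.~Haefliger, Homotopy and integrability, in \emph{Manifolds--Amsterdam 1970}, Lecture Notes in Math. 197, Springer, 1971.

\bibitem{Hu} S.~Hurder, On the secondary classes of foliations with trivial normal bundles, \emph{Comment. Math. Helv.} 56 (1981).

\bibitem{Ko} N.~Koiso, Hypersurfaces of Einstein manifolds, \emph{Ann. Sci. \'Ecole Norm. Sup.} 14 (1981).

\bibitem{Mo} V.~Moncrief, Spacetime symmetries and linearization stability of the Einstein equations I, \emph{J. Math. Phys.} 16 (1975).

\bibitem{Mor} C.~B.~Morrey, \emph{Multiple Integrals in the Calculus of Variations}, Springer, 1966.

\bibitem{Ph} A.~Phillips, Submersions of open manifolds, \emph{Topology} 6 (1967).

\bibitem{Se} G.~Segal, Classifying spaces related to foliations, \emph{Topology} 17 (1978).

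\bibitem{To} J.-C.~Tougeron, \emph{Id\'eaux de fonctions diff\'erentiables}, Springer, 1972.

\end{thebibliography}

\end{document}
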